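\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist{nosep,leftmargin=2.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathscr D}
\newcommand{\En}{\mathscr E}
\newcommand{\Gd}{\mathscr G}
\newcommand{\K}{\mathcal K}
\newcommand{\Lop}{\mathcal L}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\osc}{osc}

\title[Resistor Networks without Ellipticity or Moments]{First Order Homogenization and Gaussian Fluctuations of Resistor Networks without Ellipticity or Moments}
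\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the resistor network on $\Z^d$, $d\ge2$, with independent conductances of an arbitrary common law on $[0,\infty)$, assuming only that the positive edges are supercritical. We prove that the mixed cell problem and the Dirichlet problem homogenize at first order in the maximum norm, up to a power of the logarithm. We also prove a central limit theorem for the conductance between two opposite faces of a cube. For the supercritical percolation cluster this solves a problem of Biskup.
\end{abstract}
\maketitle

\section{Introduction}

Random resistor networks are the standard discrete model of conduction in a disordered medium. On large scales such a network behaves like a homogeneous conductor. Its effective conductivity is measured by applying a voltage across two opposite faces of a cubic sample and insulating the other faces. One then wants to know the error of the homogenized description and the fluctuations of the measured value. Both questions are hardest when bonds may be absent, or when the conductances range over many orders of magnitude.

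We consider the equation
\[
\sum_{y\sim x}a(xy)\bigl(u(x)-u(y)\bigr)=0,\qquad x\in\Z^d,\quad d\ge2,
\]
where the conductances $a(e)$ are independent with a common law $\mu$ on $[0,\infty)$. Our only assumption is
\begin{equation}\label{eq:H}
\mu((0,\infty))>p_c,
\end{equation}
where $p_c$ is the threshold of bond percolation on $\Z^d$. Below this threshold a large sample does not conduct, with high probability.

The qualitative theory is available in this generality. Following work of \textsc{Biskup and Prescott}~\cite{BP} and \textsc{Mathieu}~\cite{Mat}, among others, \textsc{Andres, Barlow, Deuschel and Hambly}~\cite{ABDH} proved the quenched invariance principle under~\eqref{eq:H}. Rates have required more. For uniformly elliptic conductances the optimal estimates go back to \textsc{Gloria and Otto}~\cite{GO}; see also~\cite{GNO,AKM}. \textsc{Armstrong and Dario}~\cite{AD}, \textsc{Dario}~\cite{Dar} and \textsc{Dario and Gu}~\cite{DG} treated laws supported in $\{0\}\cup[\lambda,1]$. \textsc{Andres and Neukamm}~\cite{AN} and, recently, \textsc{Gloria and Qi}~\cite{GQ} bounded the correctors for degenerate conductances under moment assumptions. In the continuum, \textsc{Armstrong and Kuusi}~\cite{AK} obtained algebraic rates under a coarse-grained ellipticity condition. To our knowledge, no rate has been proved under~\eqref{eq:H} alone.

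Concerning fluctuations, \textsc{Wehr}~\cite{Wehr} bounded the variance of the conductance of a cube from below, and \textsc{Benjamini and Rossignol}~\cite{BR} asked for its limit law. Central limit theorems were proved by \textsc{Nolen}~\cite{Nol}, \textsc{Rossignol}~\cite{Ros} and \textsc{Gloria and Nolen}~\cite{GN} on the torus, and by \textsc{Biskup, Salvi and Wolff}~\cite{BSW} for affine Dirichlet data and small contrast. These theorems assume uniform ellipticity. \textsc{Biskup}~\cite[Problem~1.19]{Bis} posed the problem of proving the Gaussian limit for the supercritical percolation cluster between two opposite faces of a box.

Our starting point is the work of \textsc{Ming and Yu}~\cite{MY} on the mixed cell problem in planar periodic media. They write the error as a pairing of bounded correctors with flux measures. The maximum principle gives these measures a sign, so their total variation is known without any regularity of the coefficient. We use the fact that the sign does not depend on ellipticity either. It bounds the current through edges of arbitrarily large conductance, it transfers a corrector bound to a sample with electrodes, and it controls the total variation of the Green function. The planar duality of~\cite{MY}, which handles the insulated faces, is not available for $d\ge3$. We instead build these faces into a corrector on a cylinder. Bounding this corrector under~\eqref{eq:H} is the main technical step.

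We prove that, on a sample of side $L$, the potential and the measured conductivity have relative error at most $(\log L)^C/L$, outside an event of superpolynomially small probability. The same rate holds for the Dirichlet problem, where the order $1/L$ is optimal and a logarithm is in general necessary. We then prove the central limit theorem, with a rate and with positive variance, for every nonconstant law satisfying~\eqref{eq:H}. In particular, heavy tails of the conductances at zero or at infinity change neither the power of $L$ in the error nor the Gaussian limit.

Section~\ref{sec:results} contains the statements. In Section~\ref{sec:tech} we study the flux measures, the geometry of the network, the corrector and the mean flux. The error estimate, the central limit theorem and the sharpness are proved in Section~\ref{sec:proofs}.

\section{Network problems and the main results}\label{sec:results}

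Distances and diameters refer to the maximum norm, and $B(x,r)$ is the closed lattice ball. A cube of side $m$ is a translate of $Q_m=\{0,\dots,m\}^d$. For the edge $e=(x,x+\e_i)$ we write $\nabla f(e)=\nabla_if(x)=f(x+\e_i)-f(x)$. On a given finite graph, set
\[
\D(f,h)=\sum_ea(e)\nabla f(e)\nabla h(e),\qquad
\Lop h(x)=\sum_{y\sim x}a(xy)\bigl(h(x)-h(y)\bigr).
\]
Green's formula reads $\D(f,h)=\sum f\,\Lop h$. We put $\D(f)=\D(f,f)$, and write $\D(f,h;S)$ and $\D(f;S)$ for the sums over edges with both ends in $S$. A function $h$ is harmonic where $\Lop h=0$. An edge is \emph{positive} if $a(e)>0$. Positive paths and positive clusters are formed with such edges.

The parameter $L$ is a large integer. Constants $c,C$ depend only on $d$, $\mu$ and, where they occur, the data $\Omega,\bar u$ below. An event is \emph{negligible} if its probability is $O(L^{-\kappa})$ for every $\kappa$. We write
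\[
X\prec Y\quad\text{if, for some }C,\quad |X|\le(\log L)^CY\quad\text{outside a negligible event}.
\]
All such bounds will be uniform in the vertex, edge or box under consideration, so they hold simultaneously for polynomially many choices.

For $k=1,\dots,d$, the \emph{mixed cell problem} is to find $\psi_k$ minimizing $\D(\,\cdot\,;Q_L)$ subject to $\psi_k=x_k$ on the two faces $x_k\in\{0,L\}$, which we call the electrodes. A minimizer is an arbitrary constant on each positive cluster that misses the electrodes. We take this constant to be the average of $x_k$ over the cluster. The fluxes and the energy are
\[
q_{ik}(x)=a(x,x+\e_i)\nabla_i\psi_k(x),\qquad \En_L=\D(\psi_1;Q_L).
\]
The conductance between the two electrodes is $L^{-2}\En_L$.

For the \emph{Dirichlet problem}, let $\Omega$ be a Lipschitz domain with $\overline\Omega\subset(0,1)^d$. Let $\bar u\in C^3(\mathbb R^d)$ have bounded derivatives and satisfy $\Delta\bar u=0$ in $\Omega$. Put $D=\Z^d\cap L\Omega$ and $g=\bar u(\cdot/L)$. Let $u_L$ be harmonic in $D$ and equal to $g$ outside $D$. On a positive cluster contained in $D$ we take $u_L$ to be the average of $g$. Elsewhere $u_L(x)$ is the expectation of $g$ at the exit point from $D$ of the network random walk started at $x$.

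\begin{theorem}\label{thm:main}
Assume~\eqref{eq:H}. There is $\sigma=\sigma(d,\mu)>0$ such that
\begin{equation}\label{eq:cell}
\max_{Q_L}|\psi_k-x_k|+\max|q_{ik}|\prec1,\qquad
L^{-d}\En_L-\sigma\prec L^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{eq:dir}
\max_D|u_L-g|\prec L^{-1}.
\end{equation}
\end{theorem}

Without a moment assumption $\En_L$ may have infinite mean. We therefore set $X_L=\min\{\En_L,L^{2d}\}$. By~\eqref{eq:cell}, the event $X_L\ne\En_L$ is negligible. We denote the Wasserstein distance by $W_1$.

\begin{theorem}\label{thm:clt}
Assume~\eqref{eq:H}, and that $\mu$ is not a point mass. There is $s=s(d,\mu)>0$ such that
\[
\bigl|L^{-d}\Var X_L-s^2\bigr|
+W_1\Bigl(\frac{X_L-\EE X_L}{L^{d/2}},\,\mathcal N(0,s^2)\Bigr)
\le(\log L)^CL^{-1/3}.
\]
If $\EE a(e)^\delta<\infty$ for some $\delta>0$, then $X_L$ may be replaced by $\En_L$.
\end{theorem}

The Bernoulli case answers~\cite[Problem~1.19]{Bis}.

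\begin{corollary}\label{cor:perc}
Consider bond percolation on $\Z^d$ with $d\ge2$ and $p_c<p<1$. Give unit conductance to the edges of the infinite cluster in $[-N,N]^d$, and let $\En^\infty_N$ be the least energy of a potential equal to $\pm N$ on the faces $x_1=\pm N$. Then $N^{-d/2}(\En_N^\infty-\EE\En_N^\infty)$ converges in law to $\mathcal N(0,2^ds^2)$, with $s>0$.
\end{corollary}

We do not claim that the exponent $1/3$ or the powers of the logarithm are optimal. The power of $L$ in~\eqref{eq:dir} is optimal.

\begin{proposition}\label{prop:sharp}
Under the assumptions of Theorem~\ref{thm:clt}, take $\bar u(x)=x_1$. With probability tending to one, $\max_D|u_L-g|\ge c/L$. If $\mu(\{0\})>0$, the lower bound improves to $c(\log L)/L$.
\end{proposition}

\section{Main technical results}\label{sec:tech}
\subsection{Flux measures and a concentration inequality}

Fix $\Lambda$ with $\mu((\Lambda,\infty))\le1/(4d)$. An edge is \emph{heavy} if $a(e)>\Lambda$, and \emph{light} otherwise. The first lemma is the network form of the sign principle and the boundary pairing in~\cite{MY}.

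\begin{lemma}\label{lem:flux}
Let $S$ be a set of vertices of a finite network.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $x\notin S$ is joined to $S$ by a positive path. There is $G$ with $0\le G\le G(x)$, $G=0$ on $S$, and $\Lop G=\delta_x$ off $S$. The function $\nu=-\Lop G|_S$ is a probability measure, and for all $f$ and $t>0$,
\begin{equation}\label{eq:rep}
f(x)=\sum_Sf\,\nu+\D(G,f),\qquad \D(G\wedge t)\le t.
\end{equation}
\item If $h$ is harmonic at the interior vertices of a lattice rectangle $R$, then
\begin{equation}\label{eq:pair}
|\D(f,h;R)|\le2d\,|\partial R|\,\max|f|\,\max|a\nabla h|.
\end{equation}
\item Let $e$ be a heavy edge and $H$ its heavy cluster. If $h$ is constant on $S\cap H$, then
\begin{equation}\label{eq:heavy}
|a\nabla h(e)|\le\sum_{H\setminus S}|\Lop h|
+\Lambda\sum_{b\text{ light, meeting }H}|\nabla h(b)|.
\end{equation}
\end{enumerate}
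\end{lemma}

\begin{proof}
For (i), solve the equation on the positive cluster of $x$ and put $G=0$ elsewhere. The maximum principle gives $0\le G\le G(x)$, and hence $\nu\ge0$. The mass of $\nu$ is one because $\sum\Lop G=0$. The identity in~\eqref{eq:rep} is Green's formula, and $\D(G\wedge t)\le\D(G,G\wedge t)=G(x)\wedge t$. Part (ii) is Green's formula on $R$.

For (iii), we may assume $\nabla h(e)\ne0$. One of the sets $H\cap\{h\ge\max_eh\}$ and $H\cap\{h\le\min_eh\}$ misses $S$. Sum $\Lop h$ over that set. The currents through the heavy edges leaving it all have the same sign, and $e$ is one of these edges. This gives~\eqref{eq:heavy}.
\end{proof}

For a function $F$ of the conductances, $F^e$ denotes its value after $a(e)$ has been resampled. The next lemma is the usual iteration of the Efron--Stein inequality~\cite[Chapter~3]{BLM}, with an exceptional event allowed.

\begin{lemma}\label{lem:conc}
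Let $F$ depend on $N$ conductances, and let $F_0$ be a median of $F$. If $\PP(\sum_e(F^e-F)^2>V^2)\le p$ for some $V>0$, then for every integer $k\ge0$,
\[
\PP(|F-F_0|>2kV)\le2^{-k}+8Np.
\]
\end{lemma}

\begin{proof}
Let $p_k=\PP(F>F_0+2kV)$, and let $Y$ be $(F-F_0-2kV)/(2V)$ truncated to $[0,1]$. Since $\PP(Y=0)\ge1/2$,
\[
\tfrac12p_{k+1}\le\Var Y\le\sum_e\EE(Y-Y^e)_+^2\le\tfrac14p_k+Np.
\]
Thus $p_k\le2^{-k-1}+4Np$. The same argument applies to $-F$.
\end{proof}

\subsection{The backbone and local gradient bounds}

We use the following fact about Bernoulli bond percolation with $p>p_c$; see~\cite[Theorem~3.1]{Pis}, \cite[Theorem~5]{PP} and~\cite[\S7.4]{Gri}.
\begin{itemize}
\item[(P)] With probability at least $1-Ce^{-cm}$, the configuration restricted to a cube of side $m$ has a cluster touching all faces, and no other cluster of diameter at least $m/1000$.
\end{itemize}

As in~\cite{BP,Mat,ABDH}, we compare the network with a cluster of edges whose conductances are not small. Given $\lambda>0$, an edge is \emph{strong} if $a(e)\ge\lambda$. A cube $Q$ of side $m$ is \emph{regular} if it contains no heavy path of diameter at least $m/10$, and if it has a strong cluster $K(Q)$ of diameter $m$ that meets every positive path in $Q$ of diameter at least $m/10$. Here clusters are formed within $Q$. Then $K(Q)$ is the only strong cluster of $Q$ with diameter at least $m/10$. In particular,
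\begin{equation}\label{eq:nest}
K(Q')\subset K(Q)\quad\text{if $Q'\subset Q$ is regular and has side at least $m/10$}.
\end{equation}

\begin{lemma}\label{lem:regular}
There are $\lambda>0$ and $\beta\in(0,1)$ such that a cube of side $m$ is regular with probability at least $1-C\exp(-m^\beta)$.
\end{lemma}

\begin{proof}
By counting paths, the condition on heavy edges fails with probability at most $Cm^d2^{-m/10}$. Choose $\lambda_0>0$ with $\mu([\lambda_0,\infty))>p_c$, and let $\lambda\le\lambda_0$. Call $Q$ good if the event in (P) holds for the edges with $a\ge\lambda_0$, with large cluster $K_0(Q)$, and if every positive path in $Q$ of diameter at least $m/10$ is joined to $K_0(Q)$ by strong edges of $Q$. It suffices to bound the probability $p_m$ that $Q$ is not good. Applying (P) also to the positive edges, we get
\begin{equation}\label{eq:seed}
p_m\le Ce^{-cm}+Cm^d\mu((0,\lambda)).
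\end{equation}

Let $m'=\lfloor m/100\rfloor$. Choose at most $C$ subcubes of side $m'$ such that each subset of $Q$ of diameter at most $m'/2$ lies in one of them. A path of diameter at least $m/10$ has two subpaths of diameter $\lceil m'/10\rceil$ lying in two disjoint subcubes of this family. If the event in (P) holds for $Q$, then $K_0(Q')\subset K_0(Q)$ for every good subcube $Q'$. Hence, for large $m$,
\begin{equation}\label{eq:renorm}
p_m\le Cp_{m'}^2+Ce^{-cm}.
\end{equation}
The constants in~\eqref{eq:seed} and~\eqref{eq:renorm} do not depend on $\lambda$. Fix $\beta>0$ with $2\cdot200^{-\beta}\ge3/2$. Take $m_0$ large and then $\lambda$ small. By~\eqref{eq:seed}, $p_m\le\exp(-m^\beta)$ for $m_0\le m\le200m_0$, and~\eqref{eq:renorm} extends this bound to all larger $m$.
\end{proof}

From now on a \emph{box} is a translate of
\[
R=\{0,\dots,n_1\}\times\prod_{i=2}^d\{1,\dots,n_i\},
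\qquad n\le n_i\le2n,\quad L^{1/3}\le n\le L.
\]
We put $\vol R=n_1\cdots n_d$. Adding the edges from $(n_1,x')$ to $(0,x')$, with new independent conductances, turns $R$ into a \emph{cylinder} $T$.

Let $W$ be $R$ or $T$, and take all balls and cubes inside $W$. Put
\[
\ell=20\lceil(\log L)^{4/\beta}\rceil.
\]
Let $\rho(x)\le\ell+1$ be the least integer $k\ge10$ such that all cubes containing $x$ with side in $[k,\ell]$ are regular. By Lemma~\ref{lem:regular},
\begin{equation}\label{eq:rho}
\PP(\rho(x)>k)\le C\exp(-k^\beta/2).
\end{equation}
Let $\Gd_0$ be the event that $\rho\le\ell/20$ on $W$. Its complement is negligible. On $\Gd_0$, the \emph{backbone} $\K$ is the union of the sets $K(Q)$ over all cubes of side $\ell$. An \emph{island} is a positive cluster that misses $\K$. For each island, fix a nearest vertex of $\K$. A function is \emph{normalized} on the island if it is constant there and equals its value at that vertex.

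\begin{lemma}\label{lem:backbone}
On $\Gd_0$, the backbone is connected by strong edges, and the following hold for $x\in W$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every function $h$ and every $r\ge0$,
\begin{equation}\label{eq:osc}
\osc_{\K\cap B(x,r)}h\le\sum_{b\subset B(x,r+\ell),\ b\text{ strong}}|\nabla h(b)|.
\end{equation}
\item The ball $B(x,2\rho(x))$ contains the heavy cluster of $x$, and every positive path that starts in $B(x,1)$ and avoids $\K$.
\item Let $h$ be harmonic in $B(x,\ell)\setminus\K$ and normalized on the islands meeting $B(x,1)$. Then its values on $B(x,1)$ lie between its extreme values on $\K\cap B(x,8\rho(x))$, and for every edge $e$ at $x$,
\begin{equation}\label{eq:local}
|\nabla h(e)|\le\sum_{b\subset B(x,20\rho(x)),\ b\text{ strong}}|\nabla h(b)|.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Two cubes of side $\ell$ that differ by a unit shift contain a common cube of side $\ell-1$. By~\eqref{eq:nest}, their clusters intersect. The cubes of side $\ell$ meeting $B(x,r)$ are linked by unit shifts and lie in $B(x,r+\ell)$. This proves the connectedness and (i).

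Write $\rho=\rho(x)$. Enlarging cubes one unit at a time, we see from~\eqref{eq:nest} that $K(Q)\subset\K$ for every cube $Q\ni x$ with side in $[\rho,\ell]$. Thus $\K$ meets $B(x,\rho)$. Let $Q_x$ be a cube of side $20\rho$ containing $B(x,10\rho)$. A path starting in $B(x,8\rho)$ and stopped when its diameter reaches $2\rho$ lies in $Q_x$. Such a path cannot be heavy, and if it is positive then it meets $K(Q_x)\subset\K$. This proves (ii). Each vertex of $\K$ starts a strong path of diameter $2\rho$, so it also proves that $\K\cap B(x,8\rho)\subset K(Q_x)$.

For (iii), let $y\in B(x,1)\setminus\K$, and consider the set reached from $y$ by positive paths avoiding $\K$. If this set has a positive edge to $\K$, the maximum principle places $h(y)$ between the extreme values of $h$ on $\K\cap B(x,2\rho+1)$. Otherwise the set is an island, and its nearest vertices of $\K$ lie in $B(x,3\rho+1)$. This gives the first assertion. Therefore $|\nabla h(e)|\le\osc_{K(Q_x)}h$, and~\eqref{eq:local} follows.
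\end{proof}

If the hypotheses of (iii) hold at every vertex of $B(x,\ell)$, then~\eqref{eq:local} and~\eqref{eq:heavy} give, for each edge $e$ at $x$,
\begin{equation}\label{eq:crude}
(1+a(e))^2|\nabla h(e)|^2\le\ell^C\Bigl(\D(h;B(x,3\ell))+\sum_{B(x,\ell)}|\Lop h|^2\Bigr).
\end{equation}
This inequality replaces both ellipticity bounds.

\subsection{Uniform bound for the corrector on a cylinder}

In this subsection $W=T$, and $\nabla x_1$ equals one on all edges in direction $\e_1$, including the added ones. Let $\varphi$ minimize $\sum_ea\,|\nabla x_1+\nabla\varphi|^2$ on $T$. Then $\psi=x_1+\varphi$ is harmonic on the infinite strip covering $T$, where the local estimates above also hold. On $\Gd_0$, let $Pf(x)$ be the average of $f$ over $\K\cap B(x,\ell)$. We fix the free constants by requiring that $\sum_TP\varphi=0$ and that $\psi$ be normalized on the islands. Set
\[
M=1+\max_e\,(1+a(e))|\nabla\psi(e)|.
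\]

Extend $a$, $\rho$, $\varphi$ and $P\varphi$ to $\Z^d$, periodically in $x_1$ and by repeated even reflection across the planes $x_i=1/2$ and $x_i=n_i+1/2$, $i\ge2$. Edges that cross a reflecting plane get conductance zero. Then $\psi$ is harmonic on $\Z^d$, and it satisfies~\eqref{eq:local} and~\eqref{eq:crude} with balls of $\Z^d$.

To obtain constants that do not depend on $\ell$, we average the local scale $\rho$, in the spirit of~\cite{AD}. Put
\[
\omega(y)=\sum_{x:\,y\in B(x,20\rho(x))}\rho(x)^d.
\]
By~\eqref{eq:rho}, $\EE\,\omega(y)^{d+1}\le C$. For $\ell\le r\le n/4$, the sum $\sum_{B(x,r)}\omega^{d+1}$ depends on at most $Cr^d$ conductances, and changing one of them changes it by at most $\ell^C$. By the bounded differences inequality~\cite[Theorem~6.2]{BLM}, it exceeds its mean by $r^d$ with probability at most $\exp(-r^d\ell^{-C})$. Hence there are a constant $C_0$ and a power $\ell_1\ge\ell^2$ of $\ell$ such that the event
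\[
\Gd=\Gd_0\cap\Bigl\{\sum_{B(x,r)}\omega^{d+1}\le C_0r^d\text{ for all $x$ and }\ell_1\le r\le n/4\Bigr\}
\]
satisfies $\PP(\Gd^c)\le\exp(-(\log L)^3)$.

\begin{lemma}\label{lem:hole}
There is $\alpha\in(0,1)$ such that on $\Gd$ we have $M\le L^d$ and, for $\ell_1\le r\le n/50$ and $\theta\in\mathbb R$,
\begin{align}
\D(\psi;B(x,r))&\le C\ell^2r^{-2}\sum_{B(x,5r)}|\psi-\theta|^2,\label{eq:cacc}\\
M^2&\le\ell^C\Bigl(1+r^{-\alpha}\max_x\D(\psi;B(x,r))\Bigr).\label{eq:hole}
\end{align}
\end{lemma}

\begin{proof}
Compare $\psi$ with the function obtained from $x_1$ by making it constant on each heavy cluster. This shows that the energy of $\psi$ on $T$ is at most $C\ell^2L^d$. Now~\eqref{eq:crude} gives $M\le L^d$.

Let $\eta_0$ be a cutoff function equal to one on $B(x,3r)$ and to zero outside $B(x,4r)$, with $|\nabla\eta_0|\le C/r$. Let $\eta(y)$ be the maximum of $\eta_0$ over the heavy cluster of $y$. Then $\nabla\eta$ vanishes on heavy edges and outside $A=B(x,5r)\setminus B(x,2r)$. By Lemma~\ref{lem:backbone}(ii), $|\nabla\eta(yz)|\le C(\rho(y)+\rho(z))/r$. For $f=\psi-\theta$ we have the identity
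\[
\D(\eta f)=\D(f,\eta^2f)+\sum_{yz}a(yz)f(y)f(z)|\nabla\eta(yz)|^2,
\]
and $\D(f,\eta^2f)=0$ because $f$ is harmonic. This proves~\eqref{eq:cacc}.

Choose $\theta$ to be the mean of $\psi$ on $A$. Since $\rho^{2d}\le\omega^{d+1}$, the same identity, H\"older's inequality and the Sobolev--Poincar\'e inequality on the lattice annulus $A$ give
\[
\D(\psi;B(x,r))\le Cr^{-1}\|f\|_{2d/(d-1),A}^2\le Cr^{-1}\|\nabla\psi\|_{\tau,A}^2,
\qquad\tau=\frac{2d}{d+1}.
\]
Here the norms are taken for the counting measure. Let $A'=B(x,6r)\setminus B(x,r)$, and evaluate $\omega$ on an edge at one of its ends. By~\eqref{eq:local} and H\"older's inequality,
\[
\|\nabla\psi\|_{\tau,A}^2
\le C\Bigl(\sum_{b\subset A',\ b\text{ strong}}\omega(b)|\nabla\psi(b)|^\tau\Bigr)^{2/\tau}
\le C\Bigl(\sum_{A'}\omega^{d+1}\Bigr)^{1/d}\D(\psi;A')\le Cr\,\D(\psi;A').
\]
Thus $\D(\psi;B(x,r))\le C\D(\psi;A')$. Widman's hole-filling argument~\cite{Wid} now applies: we obtain $\D(\psi;B(x,r))\le\frac C{C+1}\D(\psi;B(x,6r))$, and by iteration
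\[
\D(\psi;B(x,\ell_1))\le C(\ell_1/r)^\alpha\,\D(\psi;B(x,r)).
\]
Together with~\eqref{eq:crude}, this proves~\eqref{eq:hole}.
\end{proof}

We now bound local averages of $\varphi$ in terms of $M$, and $M$ in terms of these averages. Closing such a loop by hole filling is a known strategy in the uniformly elliptic theory; see~\cite{GNO,JO}.

\begin{lemma}\label{lem:corrector}
We have $M\prec1$ and $\max_T|\varphi|\prec1$.
\end{lemma}

\begin{proof}
For $t\ge1$, let $p(t)$ be the probability that $\Gd$ fails or $M>t$. Let $\varphi_r(y)$ be the average of $P\varphi$ over the ball $B(y,r)\subset\Z^d$, and put $\gamma=(1+r)^{1-d/2}$.

\medskip\noindent\textbf{Step 1. Local averages.}
We claim that for $0\le r\le n/50$,
\begin{equation}\label{eq:avg}
\PP\bigl(\Gd\text{ fails or }\max|\varphi_r|>\ell^Ct\gamma\bigr)\le L^C\bigl(p(t)+2^{-\ell}\bigr).
\end{equation}
Fix $y$ and let $F=\mathbf 1_\Gd\,\varphi_r(y)$. The reflection $x_1\mapsto2y_1-x_1$ preserves the law of the conductances and the event $\Gd$, and it changes the sign of $F$. Hence zero is a median of $F$.

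On $\Gd$ we have $F=\sum_T\zeta\,P\varphi$. Here $\zeta$ is the image on $T$ of the uniform probability on $B(y,r)$, minus the uniform probability on $T$. We have $\|\zeta\|_2\le C\gamma$. The Poincar\'e inequality on balls of doubling radii, and finally on $T$, gives $|\sum\zeta f|\le C\gamma(\log L)\|\nabla f\|_2$. By~\eqref{eq:osc}, $\|\nabla Pf\|_2^2\le\ell^C\D(f)$.

The function $P^*\zeta$ is supported on $\K$ and has sum zero. So there is $v$ on $T$, normalized on the islands, with $\Lop v=P^*\zeta$. We have $\D(v)=\sum\zeta Pv\le\ell^C\gamma\,\D(v)^{1/2}$ and $\|P^*\zeta\|_2\le\ell^C\gamma$. Therefore~\eqref{eq:crude} gives
\begin{equation}\label{eq:dual}
\sum_e(1+a(e))^2|\nabla v(e)|^2\le\ell^C\gamma^2.
\end{equation}

Resample one edge $e$ and mark the new objects by a prime. Suppose that both configurations belong to $\Gd$ and that $M'\le t$. The equations for $\psi$ and $\psi'$ give
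\[
\sum\zeta\,P(\varphi'-\varphi)=\D(v,\varphi'-\varphi)=(a(e)-a'(e))\nabla v(e)\nabla\psi'(e).
\]
The function $(P'-P)\varphi'$ vanishes at distance more than $3\ell$ from $e$, and it is bounded by $C\ell t$. Since $|a-a'|\le(1+a)(1+a')$, we get
\[
|F^e-F|\le t\,(1+a(e))|\nabla v(e)|+C\ell t\sum_{\operatorname{dist}(x,e)\le3\ell}|\zeta(x)|.
\]
By~\eqref{eq:dual}, $\sum_e(F^e-F)^2\le\ell^Ct^2\gamma^2$ outside an event of probability at most $L^Cp(t)$. Lemma~\ref{lem:conc} with $k=\ell$ and a union bound over $y$ prove~\eqref{eq:avg}.

\medskip\noindent\textbf{Step 2. Improvement of the gradient bound.}
Let $\ell_1\le r\le r_1\le n/50$, and work outside the event in~\eqref{eq:avg}. Put $E=r_1^{-d}\max_x\D(\psi;B(x,r_1))$. The Poincar\'e inequality and~\eqref{eq:crude} give
\[
\sum_{B(x,5r_1)}|\varphi-\varphi_r|^2\le\ell^Cr^2\sum_{B(x,7r_1)}|\nabla\varphi|^2\le\ell^Cr^2r_1^d(1+E).
\]
Apply~\eqref{eq:cacc} at radius $r_1$, with $\theta$ the first coordinate of the center. We obtain
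\[
E\le\ell^{C_1}\bigl(1+(r/r_1)^2(E+t^2r^{-d})\bigr),
\]
with $C_1\ge1$ independent of $r,r_1,t$. The choice $r_1=\ell^{C_1}r$ gives $E\le2\ell^{C_1}+t^2r^{-d}$. Then~\eqref{eq:hole}, at radius $r_1$, yields
\[
M^2\le\ell^{C_2}(r^d+t^2r^{-\alpha}).
\]
Take $r$ to be a fixed power of $\ell$ with $\ell^{C_2}r^{-\alpha}\le1/8$. The condition $r_1\le n/50$ holds for large $L$. If $t^2\ge t_0^2:=8\ell^{C_2}r^d$, we conclude that $M\le t/2$. Thus
\[
p(t/2)\le L^C\bigl(p(t)+2^{-\ell}\bigr)\qquad\text{for }t\ge t_0.
\]

\medskip\noindent\textbf{Step 3. Iteration.}
By Lemma~\ref{lem:hole}, $p(L^d)\le\exp(-(\log L)^3)$. After at most $C\log L$ halvings we find $p(t_0)\le\exp(C(\log L)^2-(\log L)^3)$. Hence $M\prec1$. Now~\eqref{eq:avg} with $r=0$ and $t=t_0$ gives $P\varphi\prec1$. Since $|\varphi-P\varphi|\le C\ell M$, the proof is complete.
\end{proof}

\subsection{The mixed problem and its mean flux}

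For a box $R$, let $u_R$ solve the mixed problem with data $x_1$ on the two faces normal to $\e_1$. We use the convention of Section~\ref{sec:results} on clusters that miss these faces. Let $\En(R)=\D(u_R;R)$.

\begin{lemma}\label{lem:mixed}
For every box, $\max|u_R-x_1|\prec1$ and $\max\,(1+a)|\nabla u_R|\prec1$.
\end{lemma}

\begin{proof}
The function $u_R-\psi$ is harmonic in $R$ off the electrodes $S$, and equals $-\varphi$ on $S$. If $x\notin S$ is joined to $S$, then~\eqref{eq:rep} gives
\[
u_R(x)-x_1=\varphi(x)-\sum_S\varphi\,\nu .
\]
Since $\nu$ is a probability measure, $|u_R(x)-x_1|\le2\max|\varphi|$. On a positive cluster that misses $S$, the function $\psi$ is constant, so $x_1$ oscillates by at most $2\max|\varphi|$. The first bound follows from Lemma~\ref{lem:corrector}. It implies the second one on light edges. Outside a negligible event each heavy cluster has diameter at most $\ell$, and so meets at most one electrode. Then~\eqref{eq:heavy} gives the second bound on heavy edges.
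\end{proof}

By symmetry, this proves the first part of~\eqref{eq:cell}. For a cube $Q=z+Q_m\subset Q_L$, put
\[
J_{ik}(Q)=\sum_{x\in z+Q_{m-1}}q_{ik}(x).
\]

\begin{lemma}\label{lem:meanflux}
There is $\sigma\ge0$ such that $\En_L-\sigma L^d\prec L^{d-1}$ and, for every cube $Q\subset Q_L$ of side $m\ge1$,
\[
J_{ik}(Q)-\sigma\delta_{ik}m^d\prec m^{d-1}.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:pair} with $f=\psi_i-x_i$ and $h=\psi_k$,
\begin{equation}\label{eq:JD}
J_{ik}(Q)-\D(\psi_i,\psi_k;Q)\prec m^{d-1}.
\end{equation}
Let $\xi$ be $\e_i$ or $\e_i\pm\e_k$ with $i\ne k$, and put $\psi_\xi=\sum_j\xi_j\psi_j$. Fix a power $\ell_2\ge2\ell$ of $\ell$ such that $|\psi_\xi-\xi\cdot x|\le\ell_2$ outside a negligible event. Define
\[
N_\xi(Q)=\min\{\D(f;Q):\ |f-\xi\cdot x|\le\ell_2\text{ on }Q\}.
\]
Outside that event $\psi_\xi$ is admissible. Also $\D(f;Q)\ge\D(\psi_\xi;Q)+2\D(f-\psi_\xi,\psi_\xi;Q)$. So~\eqref{eq:pair} gives $N_\xi(Q)-\D(\psi_\xi;Q)\prec m^{d-1}$.

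Increase one conductance $a(e)$, and suppose that the heavy clusters of the new configuration have diameter at most $\ell$. If $e$ remains light, $N_\xi(Q)$ grows by at most $C\ell_2^2$. If $e$ is now heavy, replace the old minimizer on the heavy cluster of $e$ by the constant $\xi\cdot y$, with $y$ in that cluster. This shows that $N_\xi(Q)$ grows by at most $C\ell^d\ell_2^2$. By Lemma~\ref{lem:conc}, $N_\xi(Q)$ differs from its median by $\prec m^{d/2}\le m^{d-1}$.

The law of $N_{\e_i}(Q)$ does not depend on $i$ or on the position of $Q$, and $N_{\e_i+\e_k}(Q)$ and $N_{\e_i-\e_k}(Q)$ have the same law. By polarization and~\eqref{eq:JD}, there are deterministic numbers $\sigma_L(m)$ with
\[
J_{ik}(Q)-\sigma_L(m)\delta_{ik}m^d\prec m^{d-1}.
\]
The sums $J_{11}$ are additive, and $q_{11}\prec1$. Splitting a cube of side $2m$ into cubes of side $m$, or tiling $Q_L$ by them up to a layer of width $m$, we get
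\begin{equation}\label{eq:add}
\sigma_L(2m)-\sigma_L(m)\prec\frac1m,\qquad
\sigma_L(L)-\sigma_L(m)\prec\frac1m+\frac mL.
\end{equation}

It remains to remove the dependence on $L$. Let $\bar\sigma(m)$ be a median of $m^{-d}\En_m$. For $m\ge L^{1/3}$, Lemma~\ref{lem:mixed} and~\eqref{eq:pair} give
\[
\D(\psi_1;Q)-\En(Q)=\D(\psi_1-u_Q,\psi_1+u_Q;Q)\prec m^{d-1}.
\]
Thus $\sigma_L(m)-\bar\sigma(m)\prec1/m$ in this range. The second bound in~\eqref{eq:add}, used at the scales $L$ and $L'$ with $m=\lfloor\sqrt L\rfloor$, shows that $\bar\sigma(L')-\bar\sigma(L)\prec L^{-1/2}$ for $L\le L'\le2L$. Hence $\bar\sigma(L)$ has a limit $\sigma$. The first bound with $L=2m$, summed over doublings, gives $|\bar\sigma(m)-\sigma|\le(\log m)^C/m$ for large $m$. Therefore $\sigma_L(m)-\sigma\prec1/m$ for $m\ge L^{1/3}$, and by~\eqref{eq:add} for all $m$. The assertion on $\En_L$ is the case $Q=Q_L$ of~\eqref{eq:JD}.
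\end{proof}

\section{Error estimate, Gaussian fluctuations and sharpness}\label{sec:proofs}

In supercritical percolation, a cube of even side $L$ has at least $cL^{d-1}$ edge-disjoint open crossings between two given opposite faces, with probability tending to one~\cite[Theorem~7.68]{Gri}. We apply this to the strong edges. The function $\psi_1$ increases by $L$ along each crossing. By the Cauchy--Schwarz inequality, with probability tending to one along even $L$,
\begin{equation}\label{eq:lower}
\sum_{e\text{ strong}}|\nabla\psi_1(e)|^2\ge cL^d.
\end{equation}

The next lemma is the total variation bound against which the correctors are paired. We take $W=Q_L$.

\begin{lemma}\label{lem:TV}
On $\Gd_0$, let $x_0\in\K\cap D$. Let $G$ be the function of Lemma~\ref{lem:flux}\textup{(i)} for $x_0$ and $S=Q_L\setminus D$, normalized on the islands contained in $D$. Then
\[
\|(1+a)\nabla G\|_1\le\ell^CL,\qquad\|G\|_1\le\ell^CL^2.
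\]
\end{lemma}

\begin{proof}
Since $\Omega$ is Lipschitz, each vertex of $S$ is within distance $C\ell$ of a cube of side $\ell$ contained in $S$. So it is within distance $C\ell$ of $\K\cap S$, where $G=0$. In particular $x_0$ is joined to $S$ by a strong path, and $G$ exists. The normalization does not affect~\eqref{eq:rep}. Summing along this path gives $G(x_0)^2\le CL^d\D(G)=CL^dG(x_0)$, so $0\le G\le CL^d$.

Repeat the proof of Lemma~\ref{lem:backbone}(iii) with paths that avoid $\K\cup S$. It shows that the values of $G$ on $B(x,1)$ lie between its extreme values on $\K\cap B(x,C\ell)$. The same is then true of $G\wedge t$. By~\eqref{eq:osc}, \eqref{eq:rep} and the Friedrichs inequality,
\[
\|\nabla(G\wedge t)\|_2^2\le\ell^Ct,\qquad|\{G\ge t\}|\le\ell^CL^2/t.
\]
The gradient of $G\wedge2t-G\wedge t$ is supported on edges that meet $\{G\ge t\}$. By the Cauchy--Schwarz inequality its $\ell^1$ norm is at most $\ell^CL$. Sum over the $O(\log L)$ relevant values $t=2^jL^{-d}$, $j\ge0$, and note that $\|\nabla(G\wedge L^{-d})\|_1\le C$. This gives $\|\nabla G\|_1\le\ell^CL$. The bound for $a\nabla G$ follows from~\eqref{eq:heavy}, and $\|G\|_1\le L\|\nabla G\|_1$.
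\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:mixed} and~\ref{lem:meanflux} give~\eqref{eq:cell}, and~\eqref{eq:lower} gives $\sigma>0$. We turn to~\eqref{eq:dir}.

We first claim that, simultaneously for all $f$ supported within distance one of $D$,
\begin{equation}\label{eq:weak}
\sum_x(q_{ik}(x)-\sigma\delta_{ik})f(x)\prec\|\nabla f\|_1.
\end{equation}
This is an $\ell^1$ form of the multiscale Poincar\'e inequality of~\cite{AKM}. Choose $2^{j_0}\ge cL$ so that every dyadic cube of this side that meets the support of $f$ lies in $Q_L$. Let $f_j$ be the average of $f$ on dyadic cubes of side $2^j$. Then $\|f_j-f_{j+1}\|_1\le C2^j\|\nabla f\|_1$ and $\|f_{j_0}\|_1\le L\|\nabla f\|_1$. By Lemma~\ref{lem:meanflux}, the averages of $q_{ik}-\sigma\delta_{ik}$ on cubes of side $2^j$ are $\prec2^{-j}$. Writing $f=f_{j_0}+\sum_{j<j_0}(f_j-f_{j+1})$ proves~\eqref{eq:weak}.

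Let $\Phi=g(\psi_1,\dots,\psi_d)$. By~\eqref{eq:cell} and Taylor's formula,
\[
\Phi-g\prec L^{-1},\qquad
\nabla_i\Phi-\sum_k\partial_kg\,\nabla_i\psi_k\prec L^{-2}.
\]
Let $x_0$ and $G$ be as in Lemma~\ref{lem:TV}. Since $\D(G,u_L)=0$, identity~\eqref{eq:rep} gives
\[
(\Phi-u_L)(x_0)=\sum_S(\Phi-g)\,\nu+\D(G,\Phi).
\]
The boundary term is $\prec L^{-1}$ because $\nu$ is a probability measure. Put $f_{ik}(x)=G(x+\e_i)\nabla_i\partial_kg(x)$. As $\psi_k$ is harmonic in $D$, we have $\D(G\partial_kg,\psi_k)=0$, that is,
\[
\sum_{x,i}q_{ik}\,\partial_kg\,\nabla_iG=-\sum_{x,i}q_{ik}f_{ik}.
\]
Together with~\eqref{eq:weak} and Lemma~\ref{lem:TV}, this yields
\[
\D(G,\Phi)+\sigma\sum_{x,i}f_{ii}
\prec L^{-2}\|(1+a)\nabla G\|_1+L^{-3}\|G\|_1\prec L^{-1}.
\]
Moreover $\sum_{x,i}f_{ii}=\sum_DG\,(\Delta g+O(L^{-3}))\prec L^{-1}$, since $\Delta g=0$ in $D$. Hence $u_L-g\prec L^{-1}$ on $\K$. By Lemma~\ref{lem:backbone}(ii) and the maximum principle, every other value $u_L(x)$ is an average of values of $u_L$ on $\K\cap B(x,\ell)$ and of values of $g$ on $B(x,\ell)$. This proves~\eqref{eq:dir}.
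\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
For a box $R$, put $X(R)=\min\{\En(R),n_1^{2d}\}$ and $v(R)=\Var X(R)/\vol R$. We write $v_m$ when all $n_i$ equal $m$. By Lemma~\ref{lem:mixed}, the truncation acts only on a negligible event. Since $X(R)$ is polynomially bounded, negligible events may be discarded in all moment estimates.

\medskip\noindent\textbf{Step 1. The influence of an edge.}
Let $a$ and $a'$ differ only at $e$, and let $u,u'$ be any minimizers for them in $R$. As $u-u'$ vanishes on the electrodes, $\En(R)=\D(u,u')$ and $\En'(R)=\D'(u,u')$. Hence
\begin{equation}\label{eq:infl}
\En'(R)-\En(R)=(a'(e)-a(e))\nabla u(e)\nabla u'(e).
\end{equation}
For a resampled edge this is $\prec1$, by Lemma~\ref{lem:mixed}. Lemma~\ref{lem:conc} then gives
\begin{equation}\label{eq:third}
\EE|X(R)-\EE X(R)|^3\prec(\vol R)^{3/2},\qquad v(R)\prec1.
\end{equation}

\medskip\noindent\textbf{Step 2. Approximation by an independent sum.}
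Let $R$ have all $n_i\in\{L,L+1\}$, and let $m$ be an integer in $[\frac12L^{2/3},L^{2/3}]$. Split each $n_i$ into parts equal to $m$, except for one part in $[m,2m)$. This divides $R$ into boxes $R'$ that overlap only in their electrodes. Edges within an electrode carry no energy, so the variables $X(R')$ are independent. We claim that
\begin{equation}\label{eq:indep}
\Var Z\prec L^d/m,\qquad Z=X(R)-\sum_{R'}X(R').
\end{equation}

Let $u=u_R$, let $\hat u$ equal $u_{R'}$ on each $R'$, and put $w=u-\hat u$. Take $W=R$, and normalize $u$ and $\hat u$ on all islands that miss $\bigcup\partial R'$. They remain minimizers and still satisfy the bounds of Lemma~\ref{lem:mixed}. By~\eqref{eq:pair}, $\D(w;R')\prec m^{d-1}$. Call an edge deep if its distance from $\bigcup\partial R'$ exceeds $4\ell$. Then~\eqref{eq:crude} gives
\begin{equation}\label{eq:deep}
\sum_{e\text{ deep}}(1+a(e))^2|\nabla w(e)|^2\prec L^d/m.
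\end{equation}
Resample a deep edge $e$. By~\eqref{eq:infl}, outside a negligible event,
\[
Z^e-Z=(a'-a)(\nabla w\,\nabla u'+\nabla\hat u\,\nabla w')
\prec(1+a)|\nabla w|+(1+a')|\nabla w'|,
\]
with all terms evaluated at $e$. The last two terms have the same law. There are at most $C\ell L^d/m$ edges that are not deep, and $Z^e-Z\prec1$ for each of them. The Efron--Stein inequality and~\eqref{eq:deep} prove~\eqref{eq:indep}.

\medskip\noindent\textbf{Step 3. Convergence of the variance.}
The boxes $R'$ with a side different from $m$ have total volume at most $CmL^{d-1}$. By~\eqref{eq:third} and~\eqref{eq:indep},
\[
v(R)-v_m\prec m^{-1/2}+m/L\le CL^{-1/3}.
\]
The choice $m=\lfloor L^{2/3}\rfloor$ is allowed at every scale $L'\in[L,2L]$, so $v_{L'}-v_L\prec L^{-1/3}$. Summing over doublings, we find that $v_L$ converges to some $s^2\ge0$. Both $v(R)-s^2$ and $v_m-s^2$ are $\prec L^{-1/3}$. This applies to $R=Q_L$.

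\medskip\noindent\textbf{Step 4. Positivity of the variance.}
As in the lower bound of~\cite{Wehr}, we retain only the contributions of single edges. Let $R=Q_L$ with $L$ even. Choose $t_1<t_2$ with $\mu([0,t_1])>0$ and $\mu([t_2,\infty))>0$. The function $h_e(t)=\EE[X_L\mid a(e)=t]$ is nondecreasing. By Bessel's inequality and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bessel}
\Var X_L\ge\sum_e\Var h_e(a(e))\ge cL^{-d}\Bigl(\sum_e\bigl(h_e(t_2)-h_e(t_1)\bigr)\Bigr)^2.
\end{equation}
Let $f(t)$ be the value of $\En_L$ when $a(e)$ is replaced by $t$. Minimizing first with the gradient on $e$ fixed, we find $V,\varrho\ge0$ that do not depend on $t$, such that
\[
f(t)=f(0)+\frac{tV^2}{1+t\varrho},\qquad
|\nabla\psi_1(e)|=\frac V{1+t\varrho}\quad\text{when }a(e)=t>0.
\]
Consequently
\[
f(t_2)-f(t_1)=\frac{(t_2-t_1)V^2}{(1+t_1\varrho)(1+t_2\varrho)}
\ge\frac{cV^2}{(1+\lambda\varrho)^2}\ge c\,\mathbf 1_{\{a(e)\ge\lambda\}}|\nabla\psi_1(e)|^2.
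\]
Outside a negligible event $f(t_2)\le\En_L+t_2|\nabla\psi_1(e)|^2\le L^{2d}$ for all $e$, so the truncation does not act. By~\eqref{eq:lower}, the inner sum in~\eqref{eq:bessel} is at least $cL^d$. Thus $s>0$.

\medskip\noindent\textbf{Step 5. Normal approximation.}
A sum $Y$ of independent centered variables $Y_j$ satisfies $W_1(Y,\mathcal N(0,\Var Y))\le C\sum_j\EE|Y_j|^3/\Var Y$; see~\cite[Chapter~4]{CGS}. Apply this to
\[
Y=L^{-d/2}\sum_{R'}\bigl(X(R')-\EE X(R')\bigr).
\]
By Step~3, $\Var Y-s^2\prec L^{-1/3}$. By~\eqref{eq:third}, the distance is $\prec(m/L)^{d/2}\le L^{-1/3}$. By~\eqref{eq:indep}, the $L^2$ norm of $Y-L^{-d/2}(X_L-\EE X_L)$ is $\prec L^{-1/3}$. This proves the estimate for $X_L$.

Finally, suppose that $\EE a(e)^\delta<\infty$, with $\delta\le1$. Testing with step functions shows that $\En_L$ is at most $L^2$ times the total conductance of any one of $L$ independent layers of edges. Hence $\PP(\En_L>t)\le(L^Ct^{-\delta})^k$ for every $k\le L$. A fixed $k>4/\delta$ gives $\EE\En_L^4\le L^C$. Therefore $\EE(\En_L-X_L)^2$ decays faster than every power of $L$, and the last assertion follows.
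\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perc}]
After a translation, $\En_N^\infty=\En_{2N}$ unless a finite cluster joins the two electrodes. The radius of a finite supercritical cluster has an exponential tail~\cite[Theorems~8.18 and~8.21]{Gri}, so this event is negligible. Both energies are at most $CN^d$. The result follows from Theorem~\ref{thm:clt} with $L=2N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Put $w=Lu_L-x_1$. Choose $t_1<t_2\le t_3$ such that $[0,t_1]$ and $[t_2,t_3]$ have positive measure under $\mu$. With probability tending to one, some $x\in D$ has $a(x,x+\e_1)\in[t_2,t_3]$ and all its other conductances at most $t_1$. Harmonicity at $x$ gives $t_2-t_1\le4dt_3\max|w|$. This is the first bound.

Now let $\mu(\{0\})>0$. Consider a straight positive path of length $k$ in direction $\e_1$, contained in $D$, whose vertices other than the first have no further positive edge. The function $u_L$ is constant on such a path, so $\max|w|\ge k/2$. This configuration has probability at least $e^{-Ck}$ at a given place, and $D$ contains at least $cL^d/k$ independent places. Taking $k=\lfloor c\log L\rfloor$ with $c$ small gives the second bound.
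\end{proof}

\end{document}
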